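\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{defi}{Definition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{remark}[defi]{Remark}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\im}{im}

\title[The Hodge spectrum and expanding metrics]{The Hodge spectrum and expanding metrics of bounded geometry on a fixed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed connected orientable manifold of dimension $n\geq5$ is a spectral expander in all degrees. It carries metrics with sectional curvature in $[-1,1]$, injectivity radius at least $1$ and arbitrarily large volume, for which the positive spectrum of the Hodge Laplacian on forms of every degree is bounded below by a fixed constant. The metrics are obtained by thickening contractible three-dimensional simplicial complexes of bounded degree, to which they are related by a uniform spectral comparison inequality. The complexes are built from property (T) for $SL_3(\Z)$. In these dimensions, this solves the problem of Berger and Tanno on large eigenvalues under the additional constraint of bounded geometry.
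\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\geq2$. The Hodge Laplacian $dd^*+d^*d$ on $p$-forms, with absolute boundary conditions if $\partial M\neq\emptyset$, has discrete spectrum. We write $\lambda_1^{(p)}(M,g)$ for its smallest positive eigenvalue, and we call
$$\lambda(M,g):=\min_{0\leq p\leq n}\lambda_1^{(p)}(M,g)$$
the \emph{Hodge spectral gap}.

This paper decides whether a manifold of fixed topology can behave like an expander in all degrees at once. That is, can $\lambda$ stay away from zero while the volume tends to infinity and the local geometry remains under control? For a closed manifold $M$, let $\mathcal M(M)$ be the class of smooth metrics such that
\begin{itemize}
\item[H1)] all sectional curvatures lie in $[-1,1]$;
\item[H2)] the injectivity radius is at least $1$.
\end{itemize}

\begin{theorem}\label{thm:main}
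Let $M$ be a closed connected orientable manifold of dimension $n\geq5$. There exist $c=c(M)>0$ and metrics $g_l\in\mathcal M(M)$ such that $\Vol(M,g_l)\to\infty$ and
$$\lambda_1^{(p)}(M,g_l)\geq c\qquad\text{for all }l\text{ and all }0\leq p\leq n.$$
\end{theorem}

\begin{remark}
Only the value of $c$ could be improved, because $\lambda$ is bounded above on $\mathcal M(M)$ by Cheng's theorem \cite{cheng}. Some restriction on the dimension is necessary: on a fixed orientable surface, $\lambda_1^{(0)}\Vol$ is bounded \cite{yy}. We prove nothing in dimensions three and four. In dimension three, the work of Zung discussed below links expansion to large torsion homology. Dimension four is left open.
\end{remark}

\subsection{Thickening and spectral comparison}

Let $X$ be a finite cell complex, and give its real cochains the $\ell^2$ norm. The \emph{Poincar\'e constant} $P(X)$ is the least number such that every coboundary $\omega$ has a primitive of norm at most $P(X)\|\omega\|$. Thus $P(X)^{-2}$ is the smallest positive eigenvalue of the combinatorial Laplacians of $X$, in all degrees.

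For a compact Riemannian manifold, $P(M)$ is defined in the same way, with smooth exact forms and $L^2$ primitives. By Hodge theory the primitive of least norm is smooth, and
$$\lambda(M)=P(M)^{-2};$$
see \cite{dodziuk}, and \cite{mcgowan} for manifolds with boundary.

The \emph{degree} of a simplicial complex $X$ is the largest number of edges at a vertex, and $|X|$ is the number of vertices. We will define a thickening procedure which turns $X$ into a flat manifold with boundary, and prove the following comparison.

\begin{theorem}\label{thm:comparison}
Given integers $m\geq6$ and $\nu\geq1$, there is a constant $C=C(m,\nu)$ with the following property. Every finite contractible simplicial complex $X$ of dimension at most $3$ and degree at most $\nu$ has a thickening $N$, with boundary $\Sigma$, such that:
\begin{enumerate}
\item $N$ is a flat Riemannian manifold diffeomorphic to the closed $m$-ball;
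\item the second fundamental form of $\Sigma$ is bounded by $C$, and the injectivity radius of $\Sigma$ is at least $1/C$;
\item $\Vol(N)$ and $\Vol(\Sigma)$ are at least $|X|/C$;
\item $P(N)\leq C\bigl(1+P(X)\bigr)$ and $P(\Sigma)\leq C\bigl(1+P(X)\bigr)^2$.
\end{enumerate}
\end{theorem}

The heart of the paper is the construction of complexes to which this can be applied.

\begin{theorem}\label{thm:discrete}
There is a sequence of finite contractible three-dimensional simplicial complexes $X_l$ of uniformly bounded degree, with $|X_l|\to\infty$ and $\sup_lP(X_l)<\infty$.
\end{theorem}

\subsubsection*{Comments and discussion}

Our strategy comes from the work of Colbois, Girouard and Raveendran \cite{cgr} on the Steklov problem. They show that, under bounded geometry, a coarse discretization controls the spectral gap up to uniform constants. They use this to transplant expander graphs to surfaces assembled from finitely many pieces, and they make the boundary connected by means of a maximal tree. We follow the same plan for differential forms. Graphs are replaced by three-dimensional complexes, and the topology is controlled by making these complexes contractible. Discretizations of the Hodge Laplacian on closed manifolds were studied by Mantuano \cite{mantuano}.

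Two earlier results are close to Theorem \ref{thm:main}. The first has fixed topology, but concerns functions only. Adiprasito, Lackenby, Souto and Yashfe \cite{alsy} construct triangulations of bounded degree of spheres, and of other manifolds of dimension at least three, whose dual graphs are expanders. They attribute a Riemannian version on $S^3$ to unpublished work of Lackenby and Souto.

The second concerns all degrees, but lets the topology vary. In response to a question of Sarnak, Zung \cite{zung} constructs rational homology $3$-spheres of bounded geometry, with volume tending to infinity and a uniform Hodge spectral gap. He also shows that three-dimensional expanders must have a lot of torsion homology. For coexact $1$-forms on hyperbolic $3$-manifolds, see \cite{aaglz}. Theorem \ref{thm:main} shows that from dimension five on, spectral expansion forces no topological complexity.

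Two further ideas are borrowed. Choosing the cells of a complex so that its Laplacians become invertible goes back to Farber and Weinberger \cite{fw} and to Higson, Roe and Schick \cite{hrs}. Making an expander contractible by a mapping telescope is an idea which we associate with \cite{alsy}. The telescope of a tower of expander graphs is not enough here, because the cycles of the graphs produce small eigenvalues in degree one. The new ingredient is a tower of \emph{rationally acyclic} two-dimensional complexes with a uniform gap (Proposition \ref{prop:Z}).

\subsection{Applications and examples}

Together, Theorems \ref{thm:comparison} and \ref{thm:discrete} have three applications.

\subsubsection*{Application 1}
Let $\sigma_2$ denote the first non-zero Steklov eigenvalue. For domains in $\R^m$, the product $\sigma_2\Vol(\Sigma)^{1/(m-1)}$ is bounded \cite{ceg}. It was shown in \cite{cgr} that this fails for flat surfaces of growing genus. In higher dimension it fails for flat balls, even with a gap on all forms.

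\begin{theorem}\label{thm:balls}
For $m\geq6$, there are flat Riemannian manifolds $N_l$, diffeomorphic to the closed $m$-ball, such that $\Vol(N_l)$ and $\Vol(\partial N_l)$ tend to infinity, while $\lambda(N_l)$ and $\sigma_2(N_l)$ are bounded below by a positive constant.
\end{theorem}

\subsubsection*{Application 2}
The boundaries of these balls prove Theorem \ref{thm:main} for the sphere $S^n$. The general case follows by a connected sum.

\subsubsection*{Application 3}
Berger \cite{berger} asked whether $\lambda_1^{(0)}\Vol^{2/n}$ is bounded on the space of metrics of a closed manifold, and Tanno \cite{tanno} asked the same question for $p$-forms. The answer is negative for $p=0$ and $n\geq3$ by Colbois and Dodziuk \cite{cd}, and for $2\leq p\leq n-2$ by Gentile and Pagliara \cite{gp}. The degrees $1$ and $n-1$ are recorded as open in \cite{ce,at}. Egidi and Post \cite{ep} expected that the normalized eigenvalues could not diverge in all degrees together. They do, and at the fastest rate which H1) and H2) allow.

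\begin{cor}\label{cor:tanno}
On every closed connected orientable manifold $M$ of dimension $n\geq5$,
$$\sup_{g\in\mathcal M(M)}\lambda(M,g)\Vol(M,g)^{2/n}=\infty.$$
\end{cor}

\subsection{Notations}
Cochains and forms have real coefficients, and $\|\cdot\|$ is an $\ell^2$ norm, an $L^2$ norm or an operator norm. For $L^2$ forms, $d$ is taken in the sense of distributions. The letter $C$ denotes a constant which may change from line to line. Such a constant is called \emph{uniform}; its allowed dependence is stated where it is used.

\subsection{Plan of the paper}
The thickening is defined in Section \ref{sec:thick}. Section \ref{sec:prelim} contains three elementary estimates for Poincar\'e constants, which are used in Section \ref{sec:expanders} to prove Theorem \ref{thm:discrete}. The proof of Theorem \ref{thm:comparison} is completed in Section \ref{sec:comparison}, and the applications are derived in Section \ref{sec:applications}.

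\section{Thickening of simplicial complexes}\label{sec:thick}

Let $X$, $m$ and $\nu$ be as in Theorem \ref{thm:comparison}. Here and in Section \ref{sec:comparison}, uniform constants depend only on $m$, $\nu$ and the levels $a,b$ that appear below.

Fix $\nu^2+1$ points of $\R^m$, any seven of which are affinely independent. By greedy colouring, assign one of these points $c(v)$ to each vertex $v$ of $X$, so that distinct vertices at distance at most $2$ receive distinct points. For a simplex $\sigma$, let $[\sigma]$ be the convex hull of the points assigned to its vertices. Two simplices which meet have at most seven vertices in all, and these receive distinct points. Hence
\begin{equation}\label{eq:genpos}
\sigma\cap\tau\neq\emptyset\quad\Longrightarrow\quad[\sigma]\cap[\tau]=[\sigma\cap\tau].
\end{equation}

For each convex hull of at most four of the fixed points, choose a smooth convex function $q\geq0$ on $\R^m$ which vanishes exactly on this hull. For instance, write the hull as $\bigcap_i\{\ell_i\leq0\}$ with $\ell_i$ affine, and take $q=\sum_i\vartheta(\ell_i)$, where $\vartheta\geq0$ is smooth, convex and vanishes exactly on $(-\infty,0]$. The functions $q$ are proper. We multiply them by a constant so large that, whenever some of the hulls have empty intersection, so do the corresponding sets $\{q<3\}$. Let $q_\sigma$ be the function attached to $[\sigma]$, and let $B_\sigma=\{q_\sigma<3\}$.

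\begin{lemma}\label{lem:common}
Suppose that the simplices $\sigma_1,\dots,\sigma_k$ all meet $\tau$, and that $B_\tau\cap B_{\sigma_1}\cap\dots\cap B_{\sigma_k}\neq\emptyset$. Then $\tau,\sigma_1,\dots,\sigma_k$ have a common vertex.
\end{lemma}

\begin{proof}
The set $[\tau]\cap\bigcap_i[\sigma_i]$ is not empty, and by \eqref{eq:genpos} it equals $\bigcap_i[\tau\cap\sigma_i]$. Faces of the simplex $[\tau]$ with a common point have a common vertex.
\end{proof}

On the disjoint union of the sets $B_\sigma$, identify $y\in B_\sigma$ with the same point $y\in B_\tau$ whenever $\sigma\cap\tau\neq\emptyset$. By Lemma \ref{lem:common} this is an equivalence relation. Let $\Omega$ be the quotient and $\Omega_\sigma\cong B_\sigma$ the image of $B_\sigma$.

The natural map $\iota:\Omega\to\R^m$ is a local homeomorphism with bounded image. Two distinct points with the same image lie in disjoint charts, so $\Omega$ is Hausdorff. Thus $\Omega$ is an oriented flat manifold. By Lemma \ref{lem:common},
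\begin{equation}\label{eq:star}
\text{for each $y\in\Omega$, the simplices $\sigma$ with $y\in\Omega_\sigma$ have a common vertex.}
\end{equation}
In particular the cover by the charts $\Omega_\sigma$ has uniformly bounded multiplicity.

We view $q_\sigma$ as a function on $\Omega$, equal to $3$ outside $\Omega_\sigma$, and set $\Omega_\sigma'=\{q_\sigma<1\}$. The affine maps $\sigma\to[\sigma]\subset\Omega_\sigma$ fit together into a map $j:X\to\Omega$.

Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi'>0$ on $(0,1)$ and $\chi=1$ on $[1,\infty)$. Put
$$F=\prod_\sigma\chi(q_\sigma),\qquad N_a=\{F\leq a\}\quad(0<a<1).$$
The function $F$ is smooth and vanishes exactly on $j(X)$. Each $N_a$ is compact and is covered by the sets $\Omega'_\sigma$.

\begin{defi}
The thickening of $X$ is $N=N_{1/2}$, and $\Sigma=F^{-1}(1/2)$.
\end{defi}

\begin{remark}\label{rem:finite}
In the chart $\Omega_\sigma$, the function $F$ is a product of boundedly many functions taken from a finite list. Hence the pair $(q_\sigma,F|_{\Omega_\sigma})$ belongs to a finite list which depends only on $m$ and $\nu$. These models play the role of the fundamental pieces of \cite{cgr}.
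\end{remark}

\begin{lemma}\label{lem:collar}
The function $F$ has no critical point in $\{0<F<1\}$. If $0<a\leq\frac12\leq b<1$, the flow of $\nabla F/|\nabla F|^2$ identifies $\{a\leq F\leq b\}$ with the product $\Sigma\times[a,b]$, by a uniformly bi-Lipschitz diffeomorphism. Moreover, statement (2) of Theorem \ref{thm:comparison} holds.
\end{lemma}

\begin{proof}
Let $0<F(y)<1$. Take a vertex $v$ as in \eqref{eq:star}, and set $\xi=c(v)-\iota(y)$. If $y\in\Omega_\sigma$, convexity gives
$$dq_\sigma(\xi)\leq q_\sigma(c(v))-q_\sigma(y)=-q_\sigma(y)<0.$$
All the factors of $F$ are positive at $y$, and $0<q_\sigma(y)<1$ for at least one $\sigma$. Hence $dF(\xi)<0$.

By Remark \ref{rem:finite} and compactness of $\{q_\sigma\leq1\}$, the derivatives of $F$ of each order are uniformly bounded, and $|dF|\geq1/C$ on $\{a\leq F\leq b\}$. This gives the assertion about the flow. There is also a uniform $\delta_0>0$ such that the ball of radius $\delta_0$ about any point of $\Omega'_\sigma$ lies in $\Omega_\sigma$. So near each of its points, $\Sigma$ is a graph with uniformly bounded derivatives over a disc of uniform radius. Statement (2) follows.
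\end{proof}

\begin{lemma}\label{lem:retraction}
There is a map $r:\bigcup_\sigma\Omega'_\sigma\to X$ which sends each $\Omega'_\sigma$ smoothly into $\sigma$, with uniformly bounded derivative. The straight-line homotopy $H_t$ from the identity to $j\circ r$ is well defined and smooth, and it preserves each set $N_a\cap\Omega'_\sigma$.
\end{lemma}

\begin{proof}
For a vertex $v$, let $\psi_v=\prod_{\sigma\not\ni v}\chi(q_\sigma-1)$. This smooth function vanishes on $\Omega'_\sigma$ unless $v\in\sigma$, and $\sum_v\psi_v\geq1$ by \eqref{eq:star}. Let $r(y)$ be the point with barycentric coordinates $\psi_v(y)/\sum_w\psi_w(y)$. It has the stated properties.

For $y\in\Omega'_\sigma$, define $H_t(y)=(1-t)y+t\,j(r(y))$ in the convex chart $\Omega_\sigma$. This does not depend on $\sigma$, because two such simplices meet and their charts are identified. By convexity, $q_\sigma(H_t(y))\leq q_\sigma(y)$ whenever $y\in\Omega'_\sigma$. The other factors of $F$ are equal to $1$ at $y$. Therefore $F(H_t(y))\leq F(y)$.
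\end{proof}

\begin{prop}\label{prop:ball}
Statements (1) and (3) of Theorem \ref{thm:comparison} hold.
\end{prop}

\begin{proof}
By Lemma \ref{lem:retraction}, the identity of $N$ is homotopic to a map which factors through $X$. So $N$ is contractible. The map $F:N\setminus j(X)\to(0,\frac12]$ is a proper submersion, so $N\setminus j(X)$ is homotopy equivalent to $\Sigma$. The polyhedron $j(X)$ has codimension at least $3$. By general position, $N\setminus j(X)$ is connected and simply connected, and hence so is $\Sigma$. A compact contractible smooth manifold of dimension at least $6$ with simply connected boundary is diffeomorphic to a ball \cite[\S9, Proposition A]{milnor}. This proves (1).

As $v$ ranges over the vertices, the sets $\{\chi(q_v)\leq\frac12\}\subset N$ are disjoint and have volume at least $1/C$. Thus $\Vol(N)\geq|X|/C$. The divergence theorem, applied to the position vector field $\iota$, gives $m\Vol(N)\leq\sup|\iota|\Vol(\Sigma)$. This proves (3).
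\end{proof}

\section{Preliminary results}\label{sec:prelim}

\subsection{Extensions and a Hardy inequality}

The constant $P(E)$ is defined for every cochain complex $E$ of finite-dimensional Euclidean spaces. Subcomplexes carry the induced norm, and quotients carry the quotient norm. We call $E$ \emph{acyclic} if its cohomology vanishes in every degree.

\begin{lemma}\label{lem:extension}
Let $A\subset E$ be a subcomplex and let $Q=E/A$. If $A$ or $Q$ is acyclic, then
$$P(E)\leq P(Q)+P(A)\bigl(1+\|d\|P(Q)\bigr).$$
\end{lemma}

\begin{proof}
Let $x\in E$ be exact. Its image in $Q$ is exact, so there is $y\in E$ with $\|y\|\leq P(Q)\|x\|$ and $x-dy\in A$. Under either hypothesis the map $H^*(A)\to H^*(E)$ is injective. Hence $x-dy=dz$ for some $z\in A$ with $\|z\|\leq P(A)\|x-dy\|$. Then $y+z$ is the required primitive.
\end{proof}

\begin{lemma}\label{lem:hardy}
Let $n_0,\dots,n_k$ be positive numbers with $n_i\geq2n_{i-1}$. For all real $x_0,\dots,x_k$,
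$$\sum_{i=0}^kn_i(x_i-x_k)^2\leq6\sum_{i=1}^kn_i(x_i-x_{i-1})^2.$$
\end{lemma}

\begin{proof}
We have $\sqrt{n_i}\,|x_i-x_k|\leq\sum_{h>i}2^{-(h-i)/2}\sqrt{n_h}\,|x_h-x_{h-1}|$. Apply Young's convolution inequality, together with $(\sum_{h\geq1}2^{-h/2})^2<6$.
\end{proof}

\subsection{Subdivision}

By a \emph{polyhedral complex} we mean a finite cell complex of dimension at most $3$ whose cells are convex polytopes, each proper face being attached to a cell by an affine isomorphism. Several faces may be attached to the same cell. The \emph{complexity} is at most $\nu$ if each cell has at most $\nu$ faces, and at most $\nu$ faces are attached to any given cell. In that case $\|d\|$ is bounded in terms of $\nu$.

\begin{prop}\label{prop:subdivision}
Let $X$ be a polyhedral complex of complexity at most $\nu$. Its third barycentric subdivision $X'$ is a simplicial complex of degree at most $C$, and $P(X')\leq C(1+P(X))$, where $C$ depends only on $\nu$.
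\end{prop}

\begin{proof}
The first subdivision is a $\Delta$-complex, and two more subdivisions make it simplicial. Each cell is cut into boundedly many simplices, which gives the bound on the degree.

Define $I:C^*(X')\to C^*(X)$ by letting $(Iu)(e)$ be the sum of $u$ over the top-dimensional simplices of the cell $e$, oriented like $e$. This is a surjective cochain map, and the norm of $C^*(X)$ is uniformly equivalent to the quotient norm.

Filter $A=\ker I$ by the subcomplexes $A_i$ of cochains which vanish on the $(i-1)$-skeleton of $X$. Then $A_i/A_{i+1}$ is the orthogonal sum, over the $i$-cells $e$, of complexes $A(e)$. Here $A(e)$ consists of the simplicial cochains of the subdivided polytope $e$ which vanish on its boundary and, in degree $i$, have sum zero. The cohomology of an $i$-ball relative to its boundary is $\R$ in degree $i$, and it is detected by this sum. So $A(e)$ is acyclic.

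Only finitely many complexes $A(e)$ can occur for a given $\nu$. By Lemma \ref{lem:extension}, $A$ is acyclic and $P(A)\leq C$. One more application of the lemma completes the proof.
\end{proof}

\section{Contractible expanders}\label{sec:expanders}

We fix a finite presentation $\langle S\mid R\rangle$ of $\Gamma=SL_3(\Z)$. In this section, uniform constants depend only on this presentation.

\subsection{Property (T)}

For an orthogonal representation of $\Gamma$ on a real Hilbert space $H$, the presentation gives a complex
$$H\xrightarrow{\ \delta_0\ }H^S\xrightarrow{\ \delta_1\ }H^R$$
whose middle cohomology is $H^1(\Gamma,H)$. The maps $\delta_0,\delta_1$ and their adjoints are given by matrices over $\Z\Gamma$ which do not depend on $H$. The group $\Gamma$ has Kazhdan's property (T), so by Delorme's theorem $H^1(\Gamma,H)=0$ for every $H$; see \cite[Chapters 1 and 2]{bhv}. The following consequence is standard.

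\begin{lemma}\label{lem:T}
There is $\gamma>0$ such that $\delta_0\delta_0^*+\delta_1^*\delta_1\geq\gamma$ in every orthogonal representation.
\end{lemma}

\begin{proof}
Otherwise there are representations $H_i$ and unit vectors $\alpha_i\in H_i^S$ with $\delta_0^*\alpha_i\to0$ and $\delta_1\alpha_i\to0$. In an ultraproduct of the $H_i$, they define a unit vector $\alpha$ with $\delta_0^*\alpha=0$ and $\delta_1\alpha=0$. Since $H^1$ vanishes, $\alpha$ lies in $\im\delta_0$. It is also orthogonal to $\im\delta_0$, a contradiction.
\end{proof}

When $H$ is finite-dimensional, it follows that
\begin{equation}\label{eq:hodge}
H^S=\im\delta_0\oplus\im\delta_1^*\quad\text{(orthogonal sum)},\qquad\ker\delta_1=\im\delta_0,
\end{equation}
and that the non-zero eigenvalues of $\delta_0^*\delta_0$ and $\delta_1^*\delta_1$ are at least $\gamma$.

\subsection{A tower of rationally acyclic complexes}

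Let
$$V_k=\bigsqcup_{i=0}^kSL_3(\Z/2^i\Z).$$
The $i$-th term is called the $i$-th \emph{layer}. Layer $0$ is a single point $o$, layer $1$ has $168$ points, and each further layer is $256$ times larger than the previous one. The group $\Gamma$ acts on the right, transitively on each layer.

Let $D$ be the reduction map from each layer to the previous one, with $Do=o$. It commutes with $\Gamma$, it is at most $256$-to-one, and it maps $V_k$ onto $V_{k-1}$ for $k\geq1$.

We take $H=\ell^2(V_k)$, with $(g\cdot f)(v)=f(vg)$. Then $(\delta_0f)(v,s)=f(vs)-f(v)$, and $\ker\delta_0$ consists of the functions which are constant on each layer. The operator $Uf=f\circ D$ has norm at most $16$. It commutes with $\Gamma$, and hence with $\delta_0$, $\delta_1$ and their adjoints.

Let $G_k$ be the graph with vertex set $V_k$, with a \emph{horizontal} edge from $v$ to $vs$ for each $(v,s)\in V_k\times S$, and a \emph{vertical} edge from $v$ to $Dv$ for each $v\in V_k$. The vertical edge at $o$ is a loop $e_o$. These graphs have uniformly bounded degree. A $1$-cochain is a pair $(\alpha,\beta)\in H^S\oplus H$, and
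$$df=(\delta_0f,\,(U-1)f).$$

The graph $G_k$ contains two families of short loops.
\begin{itemize}
\item The \emph{relator loop} $(v,\rho)$ reads $\rho\in R$ horizontally, starting at $v$. On it, $(\alpha,\beta)$ takes the value $(\delta_1\alpha)(v,\rho)$.
\item The \emph{square} $(v,s)$ runs through $v$, $Dv$, $(Dv)s$, $vs$ and back to $v$. On it, $(\alpha,\beta)$ takes the value $((U-1)\alpha-\delta_0\beta)(v,s)$.
\end{itemize}
Filling all these loops would create too many $2$-cycles. We fill instead one combination of them for each horizontal edge, prescribed by the operator
\begin{equation}\label{eq:L}
L(\alpha,\beta)=\delta_1^*\delta_1\alpha+\delta_0\delta_0^*\bigl((U-1)\alpha-\delta_0\beta\bigr)\in H^S.
\end{equation}

Since $\delta_1^*$ and $\delta_0\delta_0^*$ are matrices over $\Z\Gamma$, the number $L(\alpha,\beta)(v,s)$ is a finite integer combination of values of $(\alpha,\beta)$ on relator loops and squares based at points $vg$. The coefficients, the types of the loops and the elements $g\in\Gamma$ depend only on $s$. Fix an order for the terms and a word for each $g$.

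Define a closed path $w_{v,s}$ based at $v$ as follows. For each term in turn, go horizontally from $v$ to $vg$ along the chosen word, run around the loop as many times as the coefficient prescribes, and return the same way. If necessary, add a backtrack so that the length is at least $3$. The value of $(\alpha,\beta)$ on $w_{v,s}$ is $L(\alpha,\beta)(v,s)$, and the length of $w_{v,s}$ depends only on $s$.

\begin{defi}
The complex $Z_k$ is obtained from $G_k$ by attaching a regular polygon along each path $w_{v,s}$, and one triangle along $e_oe_o^{-1}e_o$.
\end{defi}

These are polyhedral complexes of uniformly bounded complexity. Their cochain complexes are
$$H\longrightarrow H^S\oplus H\longrightarrow H^S\oplus\R,\qquad d(\alpha,\beta)=\bigl(L(\alpha,\beta),\,\beta(o)\bigr).$$
The map $D$ induces a map of graphs $G_k\to G_{k-1}$ which sends $w_{v,s}$ to $w_{Dv,s}$ and $e_o$ to $e_o$. It therefore extends to a map $D:Z_k\to Z_{k-1}$ which sends each cell isomorphically onto a cell, and which is at most $256$-to-one on cells.

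\begin{prop}\label{prop:Z}
Each $Z_k$ is connected, $H^1(Z_k;\R)=H^2(Z_k;\R)=0$, and $P(Z_k)\leq C$.
\end{prop}

\begin{proof}
\textbf{Step 1: functions.} Write $f=f_0+f_1$, with $f_0\in\ker\delta_0$ and $f_1\perp\ker\delta_0$. Then $\|f_1\|\leq\gamma^{-1/2}\|\delta_0f\|$, and so
$$\|(U-1)f_0\|\leq\|(U-1)f\|+17\|f_1\|\leq C\|df\|.$$
Let $x_i$ be the value of $f_0$ on the $i$-th layer and $n_i$ the size of this layer. Then $\|(U-1)f_0\|^2=\sum_{i\geq1}n_i(x_i-x_{i-1})^2$. Lemma \ref{lem:hardy} gives $\|f-x_k\|\leq C\|df\|$. So $Z_k$ is connected, and exact $1$-cochains have uniformly controlled primitives.

\smallskip\noindent
\textbf{Step 2: cocycles of degree one.} Suppose that $d(\alpha,\beta)=0$. The two terms in \eqref{eq:L} are orthogonal, so both vanish. This means that
$$\delta_1\alpha=0,\qquad\delta_0^*\bigl((U-1)\alpha-\delta_0\beta\bigr)=0.$$
By \eqref{eq:hodge}, $\alpha=\delta_0f$ for some $f$. The second equation becomes $\delta_0^*\delta_0((U-1)f-\beta)=0$. Hence $\beta-(U-1)f$ is constant on each layer. It vanishes at $o$, because $\beta(o)=0$ and $Do=o$. Solving layer by layer, we write it as $(U-1)f_0$ with $f_0\in\ker\delta_0$. Then $(\alpha,\beta)=d(f+f_0)$.

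\smallskip\noindent
\textbf{Step 3: cochains of degree two.} Let $(\omega,x)\in H^S\oplus\R$. By \eqref{eq:hodge} and the lower bound $\gamma$, we can write
$$\omega=\delta_1^*\delta_1\alpha-\delta_0\delta_0^*\delta_0\beta_1,$$
with $\alpha\in\im\delta_1^*$, $\beta_1\perp\ker\delta_0$ and $\|\alpha\|+\|\beta_1\|\leq C\|\omega\|$. Since $\delta_0^*\alpha=0$, we have $\delta_0^*(U-1)\alpha=0$. The indicator function $\mathbf 1_o$ lies in $\ker\delta_0$, so $\beta_1(o)=0$. Therefore
$$d(\alpha,\beta_1+x\mathbf 1_o)=(\omega,x).$$
Every $2$-cochain is thus exact, with a uniformly controlled primitive.
\end{proof}

\subsection{The telescope}

The complexes $Z_k$ are acyclic over $\R$, but we have no control of their fundamental groups or of their torsion. The next step removes both without losing the gap.

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
Let $T_l$ be the mapping telescope of
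$$Z_l\xrightarrow{D}Z_{l-1}\xrightarrow{D}\cdots\xrightarrow{D}Z_0,$$
and let $Y_l$ be the union of $T_l$ with the cone over $Z_0$. This is a three-dimensional polyhedral complex of uniformly bounded complexity, with at least $|V_l|$ vertices. It deformation retracts onto the cone, so it is contractible.

An $i$-cochain on $T_l$ consists of cochains $u_k\in C^i(Z_k)$ for $0\leq k\leq l$ and $w_k\in C^{i-1}(Z_k)$ for $1\leq k\leq l$. The differential is
$$d(u,w)=\bigl((du_k)_k,\ (u_k-D^*u_{k-1}-dw_k)_k\bigr).$$
Let $A$ be the subcomplex in which every $u_k$ and every $w_k$ is a constant $0$-cochain. Its differential sends $(x_k)$ to $(x_k-x_{k-1})$, and the $k$-th coordinate has weight $|V_k|$ in the squared norm. Since $|V_k|\geq2|V_{k-1}|$, Lemma \ref{lem:hardy} gives $P(A)\leq\sqrt6$.

Let $\widetilde C_k$ be the quotient of $C^*(Z_k)$ by the constants. By Proposition \ref{prop:Z}, it is acyclic and $P(\widetilde C_k)\leq C$. In $Q=C^*(T_l)/A$, consider the subcomplex $\{u=0\}$. Up to sign and a shift of degree, both this subcomplex and the quotient of $Q$ by it are orthogonal sums of the complexes $\widetilde C_k$. By Lemma \ref{lem:extension}, $Q$ is acyclic and $P(Q)\leq C$. A second application of the lemma gives $P(T_l)\leq C$.

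The kernel of the restriction map $C^*(Y_l)\to C^*(T_l)$ is the cochain complex of the cone relative to $Z_0$. It does not depend on $l$, and it is acyclic by Proposition \ref{prop:Z} with $k=0$. Hence $P(Y_l)\leq C$, again by Lemma \ref{lem:extension}. By Proposition \ref{prop:subdivision}, the third barycentric subdivision $X_l$ of $Y_l$ has all the required properties.
\end{proof}

\section{Proof of the main comparison inequality}\label{sec:comparison}

We return to the notation of Section \ref{sec:thick}, and write $K=1+P(X)$. It remains to prove statement (4) of Theorem \ref{thm:comparison}. Its two inequalities are Propositions \ref{prop:N} and \ref{prop:Sigma}.

\subsection{Discretization of differential forms}

A \emph{piecewise smooth form} on $X$ is a family of smooth forms on the simplices, compatible with restriction to faces. Integration over simplices is a cochain map $I$ from these forms to $C^*(X)$. Whitney forms give a cochain map $W$ in the other direction.

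We use Dupont's homotopy \cite{dupont}. It is a linear operator $h$ of degree $-1$ on piecewise smooth forms such that
$$\alpha-WI\alpha=dh\alpha+hd\alpha.$$
It is defined simplex by simplex, after ordering the vertices. On a simplex $\sigma$, it is a fixed finite sum of products of Whitney forms with compositions of the radial homotopy operators centred at the vertices. In particular, $\sup_\sigma|h\alpha|\leq C\sup_\sigma|\alpha|$.

\begin{lemma}\label{lem:primitive}
Let $0<a<b<1$. Every closed $L^2$ form $\omega$ of positive degree on the interior of $N_b$ has a primitive $\theta$ on the interior of $N_a$ with
$$\|\theta\|_{L^2(N_a)}\leq CK\|\omega\|_{L^2(N_b)}.$$
\end{lemma}

\begin{proof}
\textbf{Step 1: smoothing.} Choose a uniform $\delta\in(0,\delta_0)$ with $\delta\sup|dF|<b-a$. For $z\in\R^m$ with $|z|\leq\delta$, let $t_z$ be the time-one map of the constant vector field $z$ on $\Omega$. It embeds $N_a$ isometrically in the interior of $N_b$. Fix a smooth probability density $\rho$ supported in $\{|z|<\delta\}$, and set
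$$\omega_1=\int\rho(z)\,t_z^*\omega\,dz,\qquad\theta_1=-\int\rho(z)\int_0^1t_{sz}^*(i_z\omega)\,ds\,dz.$$
By Cartan's formula, $\omega=\omega_1+d\theta_1$. Moreover $\|\theta_1\|_{L^2(N_a)}\leq\delta\|\omega\|$.

In each chart $\omega_1$ is a convolution, so it is smooth and closed, and
$$\mu_\sigma:=\sup_{N_a\cap\Omega'_\sigma}|\omega_1|\leq C\|\omega\|_{L^2(N_b\cap\Omega_\sigma)}.$$
Since the charts have bounded multiplicity,
\begin{equation}\label{eq:sup}
\sum_\sigma\mu_\sigma^2\leq C\|\omega\|^2.
\end{equation}

\smallskip\noindent
\textbf{Step 2: retraction.} Let $\alpha=j^*\omega_1$. This is a closed piecewise smooth form with $\sup_\sigma|\alpha|\leq C\mu_\sigma$. The homotopy $H_t$ of Lemma \ref{lem:retraction} has uniformly bounded derivative and preserves $N_a\cap\Omega'_\sigma$. The homotopy formula therefore gives
$$\omega_1=r^*\alpha+d\theta_2,\qquad|\theta_2|\leq C\mu_\sigma\quad\text{on }N_a\cap\Omega'_\sigma.$$

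\smallskip\noindent
\textbf{Step 3: the discrete problem.} The cocycle $I\alpha$ has norm at most $C\|\omega\|$, by \eqref{eq:sup}. As $X$ is contractible, $I\alpha=du$ for a cochain $u$ with $\|u\|\leq CP(X)\|\omega\|$. Then $\alpha=d(h\alpha+Wu)$.

The map $r$ sends each open set $\Omega'_\sigma$ smoothly into $\sigma$. So $\theta_3=r^*(h\alpha+Wu)$ is a smooth form, $d\theta_3=r^*\alpha$, and
$$|\theta_3|\leq C\Bigl(\mu_\sigma+\max_{\tau\subset\sigma}|u(\tau)|\Bigr)\quad\text{on }N_a\cap\Omega'_\sigma.$$
The sets $\Omega'_\sigma$ cover $N_a$ and have bounded volume, and $X$ has bounded degree. Summing over $\sigma$ shows that $\theta=\theta_1+\theta_2+\theta_3$ satisfies the required bound.
\end{proof}

\subsection{The thickening and its boundary}

\begin{prop}\label{prop:N}
We have $P(N)\leq CK$.
\end{prop}

\begin{proof}
Fix an increasing diffeomorphism $\phi:[\frac18,\frac12]\to[\frac18,\frac15]$ which is the identity near $\frac18$. In the product coordinates of Lemma \ref{lem:collar}, set $\Psi_s(x,t)=(x,(1-s)t+s\phi(t))$, and extend $\Psi_s$ by the identity on $N_{1/8}$. The maps $\Psi_s:N\to N$, $0\leq s\leq1$, are uniformly bi-Lipschitz embeddings, and $\Psi_1(N)=N_{1/5}$.

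Let $\omega$ be a smooth exact form on $N$. The homotopy formula gives $\omega=\Psi_1^*\omega+d\theta'$ with $\|\theta'\|\leq C\|\omega\|$. Let $\theta$ be the primitive on $N_{1/4}$ given by Lemma \ref{lem:primitive}. Then $\Psi_1^*\theta+\theta'$ is a primitive of $\omega$ of norm at most $CK\|\omega\|$.
\end{proof}

\begin{prop}\label{prop:Sigma}
We have $P(\Sigma)\leq CK^2$.
\end{prop}

\begin{proof}
Let $\omega=d\theta_0$ be a smooth exact $k$-form on $\Sigma$, with $1\leq k\leq m-1$. We first extend it to a closed form of controlled norm.

Identify $\{0.1\leq F\leq0.9\}$ with $\Sigma\times[0.1,0.9]$, and let $\pi$ be the projection onto $\Sigma$. Let $\phi$ be a fixed smooth function of $F$ which vanishes for $F\leq0.15$ and equals $1$ for $F\geq0.2$. The form
$$\eta=d(\phi\,\pi^*\omega)=d\phi\wedge\pi^*\omega=-d(d\phi\wedge\pi^*\theta_0)$$
satisfies $\|\eta\|\leq C\|\omega\|$. It has a smooth primitive supported in $N_{0.2}$.

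Let $\kappa$ be a smooth compactly supported $(m-k-1)$-form on $\Omega$. By Lemma \ref{lem:primitive}, $d\kappa$ has a primitive $\kappa'$ on $N_{0.3}$ of norm at most $CK\|d\kappa\|_{L^2(N_{0.4})}$. The form $\kappa-\kappa'$ is closed, so $\int\eta\wedge(\kappa-\kappa')=0$. Hence
$$\Bigl|\int\eta\wedge\kappa\Bigr|\leq CK\|\omega\|\,\|d\kappa\|_{L^2(N_{0.4})}.$$
By the Riesz representation theorem, there is an $L^2$ form $\zeta$ of degree $k$, vanishing outside $N_{0.4}$, such that $\|\zeta\|\leq CK\|\omega\|$ and
$$\int\eta\wedge\kappa=(-1)^{k+1}\int\zeta\wedge d\kappa\qquad\text{for all }\kappa.$$
In other words, $d\zeta=\eta$ on $\Omega$.

The form $\phi\,\pi^*\omega-\zeta$ is therefore closed on $N_{0.9}$, and its norm is at most $CK\|\omega\|$. By Lemma \ref{lem:primitive}, it has a primitive $\theta$ on $N_{0.8}$ of norm at most $CK^2\|\omega\|$.

On $\Sigma\times(0.5,0.8)$ we have $d\theta=\pi^*\omega$. Let $\theta_t$ be the component of $\theta$ tangent to $\Sigma\times\{t\}$, and fix a smooth probability density $\rho$ supported in $(0.5,0.8)$. Then $\int\rho(t)\theta_t\,dt$ is a primitive of $\omega$ on $\Sigma$, of norm at most $CK^2\|\omega\|$.
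\end{proof}

Together with Lemma \ref{lem:collar} and Proposition \ref{prop:ball}, this proves Theorem \ref{thm:comparison}.

\section{Applications}\label{sec:applications}

Let $X_l$ be the complexes of Theorem \ref{thm:discrete}. For $m\geq6$, we now write $N_l$ for the $m$-dimensional thickening of $X_l$ and $\Sigma_l$ for its boundary. Constants in this section are independent of $l$. By Theorem \ref{thm:comparison}, the volumes of $N_l$ and $\Sigma_l$ tend to infinity, and
$$P(N_l)\leq C,\qquad P(\Sigma_l)\leq C.$$

\subsection{Flat balls}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
Only the Steklov estimate remains. The collar of Lemma \ref{lem:collar} gives the trace inequality $\int_{\Sigma_l}u^2\leq C\int_{N_l}(u^2+|du|^2)$. If $\bar u$ is the mean of $u$ over $N_l$, then
$$\int_{\Sigma_l}(u-\bar u)^2\leq C\bigl(1+P(N_l)^2\bigr)\int_{N_l}|du|^2.$$
By the variational characterization of $\sigma_2$, it follows that $\sigma_2(N_l)\geq1/C$.
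\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=n+1\geq6$. Each $\Sigma_l$ is diffeomorphic to the standard sphere $S^n$. By statement (2) of Theorem \ref{thm:comparison} and the Gauss equation, its curvature is uniformly bounded and its injectivity radius is uniformly positive.

By Remark \ref{rem:finite}, after passing to a subsequence, all the $\Sigma_l$ contain an isometric copy of one closed Riemannian coordinate ball $B_3$. Let $B_1\subset B_2\subset B_3$ be concentric closed coordinate balls of increasing radii. Let $Q$ be the complement of an open ball in $M$. Give $Q$ a fixed metric for which a collar of $\partial Q$ is isometric to $B_3\setminus B_1$, with $\partial Q$ corresponding to $\partial B_3$. Denote by $Q_0$ the complement of this collar in $Q$.

Replace $B_3\subset\Sigma_l$ by $Q$. The resulting manifold $M_l$ is a connected sum of $M$ with the standard sphere, so it is diffeomorphic to $M$. Its curvature and injectivity radius are uniformly controlled, and its volume tends to infinity. We now bound $P(M_l)$.

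Let $\omega$ be a smooth exact $k$-form on $M_l$. On the fixed manifold $Q$ it has a smooth primitive $\theta_1$ with $\|\theta_1\|\leq C\|\omega\|$. Fix a cut-off function $\phi_1$, supported in the interior of $Q$ and equal to $1$ on $Q_0\cup(B_2\setminus B_1)$. Then
$$\omega'=\omega-d(\phi_1\theta_1)$$
is exact, vanishes on $Q_0\cup(B_2\setminus B_1)$, and satisfies $\|\omega'\|\leq C\|\omega\|$. We regard it as a closed form on $\Sigma_l$ which vanishes on $B_2$.

This form is exact on $\Sigma_l$. For $k<n$, this holds because $\Sigma_l$ is a sphere. For $k=n$, it holds because $M_l$ is orientable, so that the integral of $\omega'$ is zero. Hence $\omega'=d\theta_2$ on $\Sigma_l$, with $\theta_2$ smooth and $\|\theta_2\|\leq C\|\omega\|$. Note that $\theta_2$ is closed on $B_2$. There are two cases.

\smallskip\noindent
\textbf{Case 1}: $k=1$. The function $\theta_2$ is constant on $B_2$. Let $\theta_3$ be the function on $M_l$ which equals $\theta_2$ on $\Sigma_l\setminus B_1$ and equals this constant on $Q_0$.

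\smallskip\noindent
\textbf{Case 2}: $k\geq2$. Write $\theta_2=d\psi$ on $B_2$, with $\|\psi\|\leq C\|\theta_2\|$. Fix a cut-off function $\phi_2$, supported in the interior of $B_2$ and equal to $1$ near $B_1$. Let $\theta_3$ be $\theta_2-d(\phi_2\psi)$ on $\Sigma_l\setminus B_1$, extended by zero to $Q_0$.

\smallskip
In both cases $d\theta_3=\omega'$ on $M_l$, and $\|\theta_3\|\leq C\|\omega\|$. So $\phi_1\theta_1+\theta_3$ is a primitive of $\omega$ of norm at most $C\|\omega\|$. This proves that $P(M_l)\leq C$, that is, $\lambda(M_l)\geq C^{-2}$. Multiplying all the metrics by one large constant gives H1) and H2).
\end{proof}

\subsection{Large normalized eigenvalues}

\begin{proof}[Proof of Corollary \ref{cor:tanno}]
The metrics $g_l\in\mathcal M(M)$ of Theorem \ref{thm:main} satisfy
$$\lambda(M,g_l)\Vol(M,g_l)^{2/n}\geq c\,\Vol(M,g_l)^{2/n}\longrightarrow\infty.\qedhere$$
\end{proof}

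\begin{remark}
The hypothesis $n\geq5$ is used only through the condition $m\geq6$ in Section \ref{sec:thick}. That condition makes it possible to immerse a three-dimensional complex by general position, as in \eqref{eq:genpos}, and to recognize its thickening as a ball. Reaching $n=4$ by this method would require five-dimensional thickenings of the complexes $X_l$, which we do not know how to construct.
\end{remark}

\end{document}
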